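\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fn}{\mathfrak{n}}
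\newcommand{\fj}{\mathfrak{j}}
\newcommand{\sw}{\mathsf{w}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ch}{Ch}

\title{Surface mapping class groups and symplectomorphisms of 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be the blow-up of $\PP^3$ along a canonical curve of genus four, with its monotone symplectic form. Rubin-Blaier found a symplectomorphism of $Y$ which is smoothly isotopic to the identity and has infinite order in $\pi_0\Symp(Y)$. We determine the kernels of the full symplectic and smooth monodromy of $Y$. The genus four mapping class group is a retract of $\pi_0\Symp(Y)$. Its smoothly trivial part is exactly the Chillingworth subgroup, which has index $3^8$ in the Torelli group. The Floer ranks of vanishing cycles are geometric intersection numbers of curves.

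The symplectic statements come from a rigidity theorem for Dehn twists in monotone manifolds, proved by realizing all $\Z/2$-graded $A_\infty$-structures on an $A_{2g}$-chain of odd-dimensional spheres by matrix factorizations. The same method shows that every simply connected monotone six-manifold containing an $A_4$-chain of Lagrangian spheres has a non-abelian free group of smoothly trivial symplectic mapping classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(M,\omega)$ be a closed, simply connected symplectic manifold of dimension $2n$. A symplectomorphism of $M$ may be deformed through symplectomorphisms or through arbitrary diffeomorphisms. The following group measures the difference.

\begin{definition}
We write $\cK(M)$ for the kernel of $\pi_0\Symp(M,\omega)\to\pi_0\Diff^+(M)$. Its nontrivial elements are called \textbf{exotic}.
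\end{definition}

In dimension four, squares of Dehn twists in Lagrangian spheres give many exotic elements \cite{Se4d}. For odd $n$, the twist in a sphere with nonzero rational class has infinite order on homology, so one has to study longer words in twists. If Floer cohomology is $\Z$-graded, a chain of spheres generates a faithful braid group action, by Khovanov--Seidel \cite{KS} and Seidel--Thomas \cite{ST}.

On a Fano manifold the grading is lost, and new relations do appear. Smith \cite{Sm} identified a summand of the Fukaya category of an intersection of two quadrics with the Fukaya category of a surface. He deduced that a finite extension of the hyperelliptic mapping class group acts faithfully, and he discussed the expectation that blowing up a curve should produce such a summand. Daemi and Scaduto \cite{DS} proved faithfulness for odd character varieties by gauge theory. Kim \cite{Kim} constructed a substitute for the grading on summands where quantum multiplication by $c_1$ is a scalar, and obtained faithful braid group actions on certain Fano 4-folds.

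Our starting point is the Fano 3-fold $Y=\mathrm{Bl}_C\PP^3$, where $C$ is a smooth intersection of a quadric and a cubic, with a K\"ahler form in the class $c_1(Y)$. Using quantum Massey products, Rubin-Blaier \cite{RB} proved that for certain Lagrangian spheres $V_i',V_i''$ and some $N>0$, the product
\begin{equation}\label{eq:RB}
(\tau_{V_1'}\cdots\tau_{V_5'})^{6N}(\tau_{V_1''}\cdots\tau_{V_5''})^{6N}
\end{equation}
has infinite order in $\cK(Y)$. This is the monodromy around one loop of curves $C$. We treat all loops.

Let $\Sigma_g$ be the closed oriented surface of genus $g$ and $\Mod_g$ its mapping class group. Let $\cN$ be the set of isotopy classes of nonseparating simple closed curves, $i(\cdot,\cdot)$ the geometric intersection number, and $t_\gamma$ the Dehn twist in $\gamma$. Varying $C$ gives a homomorphism
\[
\rho:\Mod_4\longrightarrow\pi_0\Symp(Y)
\]
which takes $t_\gamma$, for $\gamma\in\cN$, to the twist in a vanishing cycle $V_\gamma$ (Section \ref{sec:family}). The \textbf{Chillingworth subgroup} $\Ch\subset\Mod_4$ consists of the classes acting trivially on the first integral homology of the unit tangent bundle $U\Sigma_4$.

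\begin{theorem}\label{thm:main}
The monodromy of $Y$ has the following properties.
\begin{enumerate}
\item There is a homomorphism $r:\pi_0\Symp(Y)\to\Mod_4$ with $r\circ\rho=\mathrm{id}$. In particular $\rho$ is injective.
\item We have $\rho(f)\in\cK(Y)$ if and only if $f\in\Ch$. Thus $\cK(Y)$ contains a subgroup of index $3^8$ of the genus four Torelli group.
\item For distinct $\gamma,\gamma'\in\cN$ we have $\dim HF^*(V_\gamma,V_{\gamma'})=i(\gamma,\gamma')$.
\end{enumerate}
\end{theorem}

It follows that one can take $N=1$ in \eqref{eq:RB}, and that each of the two factors is already exotic of infinite order (Section \ref{sec:johnson}).

Parts (1) and (3) use very little about $Y$. From now on, \emph{$M$ is monotone and $n\ge3$ is odd}.

\begin{theorem}\label{thm:rigid}
Let $g\geq2$. Suppose a homomorphism $\rho:\Mod_g\to\pi_0\Symp(M)$ takes the twist in one nonseparating curve to the twist in a Lagrangian sphere with nonzero class in $H_n(M;\Q)$. For each $\gamma\in\cN$ choose a sphere $V_\gamma$ with $\rho(t_\gamma)=[\tau_{V_\gamma}]$.
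\begin{enumerate}
\item The homomorphism $\rho$ is injective.
\item If $g\ge3$, the $V_\gamma$ split-generate a category equivalent to the derived Fukaya category $D^\pi\cF(\Sigma_g)$, and $\dim HF^*(V_\gamma,V_{\gamma'})=i(\gamma,\gamma')$ for $\gamma\ne\gamma'$.
\item If $g\ge3$ and the $[V_\gamma]$ span $H_n(M;\Q)$, then $\rho$ has a left inverse.
\end{enumerate}
\end{theorem}

A lower bound holds even when there is no mapping class group action. An \textbf{$A_k$-chain} is a sequence of $k$ Lagrangian spheres in which consecutive ones meet transversely in one point and all other pairs are disjoint. Fix an $A_{2g+1}$-chain of curves $c_1,\dots,c_{2g+1}$ on $\Sigma_g$ and put $t_j=t_{c_j}$.

\begin{theorem}\label{thm:chain}
Let $V_1,\dots,V_{2g}$ be an $A_{2g}$-chain in $M$, with $g\ge2$. For a word $\sw$ in $2g$ letters and their inverses, let $\tau_\sw$ and $t_\sw\in\Mod_g$ be the corresponding products of the $\tau_{V_j}$ and of the $t_j$. Then
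\[
\dim HF^*(\tau_\sw V_j,V_k)\ \geq\ i(t_\sw c_j,c_k)\qquad(1\le j,k\le 2g).
\]
If $\tau_\sw$ is symplectically isotopic to the identity, then $t_\sw=1$.
\end{theorem}

\begin{corollary}\label{cor:free}
If $\dim M=6$ and $M$ contains an $A_4$-chain, then $(\tau_{V_1}\tau_{V_2})^{168}$ and $(\tau_{V_2}\tau_{V_3})^{168}$ generate a free subgroup of rank two in $\cK(M)$.
\end{corollary}

The corollary applies, for example, to cubic and quartic 3-folds, which degenerate to hypersurfaces with an $A_4$ singularity.

\begin{remark}
The homological hypothesis in Theorem \ref{thm:rigid} cannot be omitted. On the quadric 3-fold, the twist in the vanishing cycle is isotopic to an element of the connected group $PO(5)$, so the trivial homomorphism would be a counterexample. For $g=4$, the manifold $Y$ shows that the bound in Theorem \ref{thm:chain} is attained whenever $t_\sw c_j\neq c_k$. We do not determine whether $r$ is injective, and we do not treat non-monotone forms on $Y$.
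\end{remark}

\subsection{Organization of the paper}
The rest of this section proves the theorems above, assuming four propositions and two lemmas whose proofs are deferred. Sections \ref{sec:systems} and \ref{sec:mf} contain the homological algebra. The computations occupy Sections \ref{sec:compI}--\ref{sec:compIV}; the last of these uses no Floer theory. We do not use the results of \cite{RB}.

Several of the methods have precedents. Lekili and Ueda \cite{LU} describe $\Z$-graded $A_\infty$-structures by unfoldings of singularities. Recognizing a Fukaya category through finite determinacy of a potential is due to Seidel \cite{Seg2}, and was used by Efimov \cite{Ef} and Smith \cite{Sm}. The construction of $r$ from spherical objects follows Auroux and Smith \cite{AS}. Our main new step is to read the decisive coefficients of the potential from relations in $\Mod_g$, so that no holomorphic curves in $M$ have to be counted.

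\subsection{Background: spherical twists, Fukaya categories}\label{sec:background}
We work over the complex Novikov field $\Lambda$, which is algebraically closed of characteristic zero. Our $A_\infty$-categories are $\Z/2$-graded and cohomologically unital, and we pass to their split-closed derived categories. For objects with finite-dimensional morphism spaces, put $h(X,X')=\dim\Hom^*(X,X')$ and let $\chi(X,X')$ be the Euler characteristic. We write $X\approx X'$ if the objects are isomorphic up to shift, and $\langle\,\cdots\rangle$ for the subcategory split-generated by a set of objects. An \emph{equivalence} is a linear equivalence of graded derived categories which takes cones to cones.

An object $V$ is \textbf{spherical} if $\Hom^*(V,V)=\Lambda[\eta]/\eta^2$ with $\eta$ odd, and composition $\Hom^*(X,V)\otimes\Hom^*(V,X)\to\Lambda\eta$ is a perfect pairing for every $X$. The twists
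\[
T_VX=\Cone\bigl(\Hom^*(V,X)\otimes V\to X\bigr),\qquad
T_V^{-1}X=\Cone\bigl(X\to\Hom^*(X,V)^\vee\otimes V\bigr)[1]
\]
are then inverse autoequivalences fixing $V$ \cite{ST}, \cite[\S5]{Sebook}. We call $X$ \textbf{essential} if $\chi(X,X')\neq0$ for some $X'$. A \textbf{chain} is a sequence of spherical objects with $h(V_j,V_k)=1$ for $|j-k|=1$ and $h(V_j,V_k)=0$ for $|j-k|>1$.

We use two standard facts about $M$, extending scalars from $\C$ to $\Lambda$.
\begin{itemize}
\item[(F1)] Oriented Lagrangian spheres with a given count $m_0$ of Maslov index two discs are objects of a $\Z/2$-graded $A_\infty$-category with Poincar\'e duality of degree $n$. Hamiltonian isotopic spheres are isomorphic, and $\chi(L,L')=\pm[L]\cdot[L']$ \cite[\S2]{Sh}.
\item[(F2)] In this category $\tau_VL\cong T_VL$. This is Seidel's exact triangle \cite[Corollary 17.17]{Sebook}; for the monotone setting see \cite[\S3]{Sm} and \cite{WW}.
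\end{itemize}
If two spheres satisfy $[L]\cdot[L']\ne0$, they are spherical objects of the same category. Indeed, the Floer differential squares to $\pm(m_0(L)-m_0(L'))$, and a graded space of nonzero Euler characteristic has no odd automorphism. So the counts agree. The algebra $HF^*(L,L)$ has dimension $0$ or $2$, and it acts unitally on $HF^*(L',L)\neq0$. Its odd generator squares to zero, again because it cannot act invertibly.

For $\cF(\Sigma_g)$, $g\ge2$, we follow \cite{AS}. A \textbf{brane on} $\gamma\in\cN$ is an embedded oriented representative of $\gamma$ with the bounding spin structure and a unitary local system of rank one. Branes are spherical.
\begin{itemize}
\item[(S1)] Branes on distinct classes $\gamma,\gamma'$ have $h=i(\gamma,\gamma')$; see \cite[\S9]{dSRS} and \cite[\S2.3]{AS}. Flux and holonomy do not affect the rank, because the components of the space of paths between the curves are simply connected.
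\item[(S2)] The twist in a brane with trivial local system acts as the geometric Dehn twist \cite[\S2.3]{AS}. Tensoring with flat line bundles on $\Sigma_g$, it follows that the twist in any brane on $\gamma$ takes branes on $\gamma'$ to branes on $t_\gamma\gamma'$.
\item[(S3)] Branes on $c_1,\dots,c_{2g}$ split-generate $D^\pi\cF(\Sigma_g)$ \cite[Proposition 2.15]{AS}.
\item[(S4)] A spherical object of $D^\pi\cF(\Sigma_g)$ with nonzero Chern character is isomorphic to a brane \cite[Theorem 1.1]{AS}. This applies to essential spherical objects, since $\chi$ factors through the Chern character.
\end{itemize}

\subsection{Outline of the main argument}

\begin{definition}
A \textbf{curve system} of genus $g\geq2$ is a family of spherical objects $(V_\gamma)_{\gamma\in\cN}$ such that
\begin{itemize}
\item[(a)] $T_{V_\gamma}V_{\gamma'}\approx V_{t_\gamma\gamma'}$ for all $\gamma,\gamma'$;
\item[(b)] $h(V_\gamma,V_{\gamma'})=1$ whenever $i(\gamma,\gamma')=1$.
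\end{itemize}
\end{definition}

\begin{example}\label{ex:geodesics}
Take the area form of $\Sigma_g$ proportional to that of a hyperbolic metric. Let $L_\gamma$ be the geodesic brane on $\gamma$ with trivial local system. By Gauss--Bonnet, the area swept by an isotopy is proportional to the change in total geodesic curvature. The model twist commutes with the half-turns of a collar of $L_\gamma$ about points of $L_\gamma$. So each twisted arc of $\tau_{L_\gamma}L_{\gamma'}$ has a centre of symmetry, and hence total curvature zero. Therefore $\tau_{L_\gamma}L_{\gamma'}$ is Hamiltonian isotopic to $L_{t_\gamma\gamma'}$. By (S1) and (S2), the $L_\gamma$ form a curve system.
\end{example}

\begin{proposition}\label{prop:A}
Under the hypotheses of Theorem \ref{thm:rigid}, the spheres $V_\gamma$ form a curve system.
\end{proposition}
\begin{proof} See Section \ref{sec:systems}. \end{proof}

\begin{proposition}\label{prop:B}
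For a curve system of genus $g\ge3$, the category $\cA=\langle V_{c_1},\dots,V_{c_{2g}}\rangle$ contains every $V_\gamma$. There is an equivalence $\Psi:\cA\to D^\pi\cF(\Sigma_g)$ which takes each $V_\gamma$ to a brane on $\gamma$.
\end{proposition}

\begin{proposition}\label{prop:C}
Let $V_1,\dots,V_{2g}$ be any chain, with $g\geq2$, and let $T_\sw$ be a word in the twists $T_{V_j}^{\pm1}$. Then $h(T_\sw V_j,V_k)\ge i(t_\sw c_j,c_k)$.
\end{proposition}
\begin{proof} Both propositions are proved in Section \ref{sec:compIII}. \end{proof}

\subsubsection{Construction of the family}\label{sec:family}
In genus four, Teichm\"uller space has complex dimension $9$, and the hyperelliptic locus is a locally finite union of submanifolds of dimension $7$. Its complement $\mathcal T^\circ$ is therefore simply connected. Blowing up the canonically embedded universal curve gives a $\Mod_4$-equivariant family of Fano 3-folds over $\mathcal T^\circ$. A partition of unity provides an invariant metric on the relative anticanonical bundle with positive curvature on each fibre. By Moser's theorem and simple connectivity, each fibre is identified with $Y$, canonically up to symplectic isotopy. This defines $\rho$.

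Consider a general pencil of $(3,3)$-curves on a smooth quadric, near a member with one node. That member is irreducible, so the monodromy of the curves is $t_\gamma$ for some $\gamma\in\cN$. Near the node the curves are $\{z=0,\ xy=t\}$, and their blow-ups have the chart $xy-zw=t$. Thus the family of 3-folds has one nondegenerate critical point. Its relative anticanonical bundle is ample also on the singular fibre: the cubics through the curve embed the blow-up in $\PP^3\times\PP^4$, with $-K=\mathcal O(1,1)$. The symplectic Picard--Lefschetz theorem \cite[\S1]{SeLES} gives $\rho(t_\gamma)=[\tau_{V_\gamma}]$.

The blow-up formula gives an equivariant isomorphism $H_3(Y)\cong H_1(\Sigma_4)$. Since $t_\gamma$ acts nontrivially, $[V_\gamma]\neq0$. Since the rational representation is irreducible, the $[V_\gamma]$ span $H_3(Y;\Q)$. So parts (1) and (3) of Theorem \ref{thm:main} follow from Theorem \ref{thm:rigid}.

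\subsubsection{Proof of Theorem \ref{thm:chain}}
The inequality follows from Proposition \ref{prop:C} and (F2). Suppose that $[\tau_\sw]=1$, and put $f=t_\sw$. Then $i(f^lc_j,c_k)\le2$ for all $j,k,l$. The curves $c_1,\dots,c_{2g}$ fill the surface, so only finitely many isotopy classes meet each of them at most twice. Hence a power of $f$ fixes every $c_j$, and $f$ has finite order by the Alexander method \cite[\S2.3]{FM}.

The intersection matrix of the $V_j$ is nondegenerate. With suitable orientations, $[c_j]\mapsto[V_j]$ therefore embeds $H_1(\Sigma_g)$ in $H_n(M;\Q)$, compatibly with the Picard--Lefschetz formulas. So $f$ lies in the Torelli group, which is torsion-free \cite[Chapter 6]{FM}, and $f=1$. \qed

\medskip
This proof only used that the spheres form a chain in the sense of Section \ref{sec:background}.

\subsubsection{Proof of Theorem \ref{thm:rigid}}
By Proposition \ref{prop:A} the $V_\gamma$ form a curve system. Together with (F2), this gives $\rho(f)V_\gamma\approx V_{f\gamma}$ for every $f\in\Mod_g$.

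Let $g=2$. The subgroup generated by $t_1,\dots,t_4$ is the preimage of $S_5$ under the action $\Mod_2\to S_6$ on Weierstrass points \cite[\S9.4]{FM}. The $V_{c_j}$ form a chain (Section \ref{sec:systems}), so $\ker\rho$ meets this subgroup trivially by the preceding proof. Thus $\ker\rho$ embeds as a normal subgroup of $S_6$ meeting $S_5$ trivially, and is trivial.

Let $g\geq3$. Part (2) follows from Proposition \ref{prop:B} and (S1). If $\rho(f)=1$ then $V_{f\gamma}\approx V_\gamma$, so $f\gamma=\gamma$ for all $\gamma\in\cN$, and $f=1$. This proves (1).

For (3), let $\cL$ be the set of Lagrangian spheres with nonzero rational homology class. Each $L\in\cL$ has nonzero intersection number with some $V_\gamma$. Hence it is an essential spherical object of the same Fukaya category, and it is not orthogonal to $\cA$. The relation $(t_1\cdots t_{2g})^{4g+2}=1$ shows that a positive word in the twists $T_{V_{c_j}}$ fixes $L$. By Lemma \ref{lem:generation} below, $L\in\cA$. By (S4), $\Psi L$ is a brane on some class $\psi(L)\in\cN$. The map $\psi:\cL\to\cN$ satisfies
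\begin{equation}\label{eq:psi}
\psi(V_\gamma)=\gamma,\qquad \psi(\tau_LL')=t_{\psi(L)}\psi(L'),\qquad h(L,L')=1\iff i(\psi L,\psi L')=1.
\end{equation}

Make $\cN$ into a graph by joining classes with intersection number one. A vertex is determined by its neighbours \cite[Lemma 7.6]{AS}, and for $g\geq3$ the automorphism group of the graph is the extended mapping class group \cite{Sch}. Symplectomorphisms permute $\cL$ and preserve $h$. They therefore permute the fibres of $\psi$ and act on the graph. We obtain a homomorphism $r$ from $\pi_0\Symp(M)$ to the extended mapping class group, with $\psi(\phi L)=r(\phi)\psi(L)$.

By \eqref{eq:psi}, each $f=r(\phi)$ satisfies $f(t_\gamma\gamma')=t_{f\gamma}(f\gamma')$. An orientation-reversing class would give $t_{f\gamma}^{-1}(f\gamma')$ instead, which is different when $i(\gamma,\gamma')=1$. So $r$ takes values in $\Mod_g$. Finally \eqref{eq:psi} gives $r(\rho(t_\gamma))=t_\gamma$, and these twists generate $\Mod_g$. \qed

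\subsection{Connection with the Johnson homomorphism}\label{sec:johnson}
Let $\bar\rho:\Mod_4\to\pi_0\Diff^+(Y)$ be the smooth monodromy and $\cI\subset\Mod_4$ the Torelli group. On $\cI$, the map $\bar\rho$ turns out to record only the contraction of the first Johnson homomorphism, modulo $3$.

\begin{proposition}\label{prop:D}
The kernel of $\bar\rho$ is $\Ch$. This group contains all separating twists, and $\cI/\Ch\cong(\Z/3)^8$.
\end{proposition}
\begin{proof} See Section \ref{sec:compIV}. \end{proof}

This completes the proof of Theorem \ref{thm:main}. The spheres in \eqref{eq:RB} are the vanishing cycles of two $A_5$ singularities of the curve. They correspond to two chains of five curves, on either side of a separating curve $\sigma$ of genus two. By the chain relation, each factor of \eqref{eq:RB} is $\rho(t_\sigma)^N$, and $\rho(t_\sigma)$ is exotic of infinite order. Moreover $\Ch$ contains pseudo-Anosov classes, so $\cK(Y)$ contains elements under which Floer ranks grow exponentially.

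\begin{proof}[Proof of Corollary \ref{cor:free}]
Both elements lie in $\cK(M)$, by Lemma \ref{lem:theta} below and because $168=6\cdot28$. The corresponding words in $\Mod_2$ are $28$th powers of twists in two intersecting separating curves. These generate a free group of rank two \cite[\S3.5]{FM}. Now apply Theorem \ref{thm:chain}.
\end{proof}

\section{Spherical objects and curve systems}\label{sec:systems}

Arguments of the following kind appear in work of Keating \cite{Ke}; for part (3) compare also \cite[\S3]{WZ}.

\begin{lemma}\label{lem:twists}
Let $V$ and $V'$ be spherical.
\begin{enumerate}
\item For all $X,X'$ we have $h(X,T_VX')\ge h(X,V)h(V,X')-h(X,X')$.
\item If $h(V,V')=1$, then $T_VV'\approx T_{V'}^{-1}V$.
\item If $V'$ is essential and $T_VV'\approx V'$, then $h(V,V')=0$ or $V\approx V'$. In particular $h(V,V')\in\{0,2\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the long exact sequence. In (2), both sides are, up to shift, the cone of a nonzero homogeneous map from $V$ to $V'$.

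For (3), suppose first that $T_VV'\cong V'[1]$. Then $2[V']=\chi(V,V')[V]$ in the Grothendieck group. Pairing with $V$ gives $\chi(V,V')=0$, so $2[V']=0$, which is impossible for an essential object. Hence $T_VV'\cong V'$, and the natural map $V'\to T_VV'$ is invertible or zero. In the first case $h(V,V')=0$. In the second, $V'$ is a summand of $\Hom^*(V,V')\otimes V$, so $V'\approx V$ by Krull--Schmidt.
\end{proof}

The next lemma is a periodic version of \cite[Corollary 5.8]{Sebook}.

\begin{lemma}\label{lem:generation}
Let $\Phi$ be a positive word in the twists of spherical objects $V_1,\dots,V_k$, in which each of them occurs. Let $X$ be spherical, with $\Phi X\approx X$ and $h(V_j,X)\ne0$ for some $j$. Then $X\in\langle V_1,\dots,V_k\rangle$.
\end{lemma}
\begin{proof}
The cone of the natural map $X\to\Phi^2X\cong X$ lies in $\langle V_1,\dots,V_k\rangle$. Consider the first twist $T_{V_j}$ to be applied for which $h(V_j,X)\neq0$. The earlier twists do not change $X$, and $X\to T_{V_j}X$ kills $\Hom^*(V_j,X)$. So the natural map is not invertible. It is therefore zero, and $X$ is a summand of its cone.
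\end{proof}

Let $d$ be the Humphries curve: it meets $c_4$ once, misses the other $c_j$ with $j\leq 2g$, and $t_1,\dots,t_{2g},t_d$ generate $\Mod_g$ \cite[\S4.4]{FM}.

\begin{lemma}\label{lem:system}
Let $(V_\gamma)$ be a curve system.
\begin{enumerate}
\item If $\gamma,\gamma'$ are disjoint and $[\gamma]\neq\pm[\gamma']$, then $h(V_\gamma,V_{\gamma'})=0$. In particular $V_{c_1},\dots,V_{c_{2g+1}}$ is a chain.
\item Every $V_\gamma$ lies in $\cA=\langle V_{c_1},\dots,V_{c_{2g}}\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $V_\gamma$ is essential by axiom (b). So by axiom (a), Lemma \ref{lem:twists}(3) applies to every pair of disjoint curves. For (1), choose $\gamma''$ meeting $\gamma$ once and missing $\gamma'$. Then $h(V_{\gamma''},V_\gamma)=1$ while $h(V_{\gamma''},V_{\gamma'})\in\{0,2\}$. Thus $V_\gamma\not\approx V_{\gamma'}$, and (1) follows.

Since $(t_1\cdots t_{2g})^{4g+2}=1$, Lemma \ref{lem:generation} gives $V_d\in\cA$. Hence $\cA$ is preserved by the twists in all Humphries objects and by their inverses. As $\Mod_g$ acts transitively on $\cN$, this proves (2).
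\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
Call $L$ a \emph{$\gamma$-sphere} if $[\tau_L]=\rho(t_\gamma)$. If $L$ is a $\gamma$-sphere, then $\rho(f)L$ is an $f\gamma$-sphere. The twist $\tau_L$ acts on $H_n(M;\Q)$ by a nontrivial transvection, which determines $[L]$ up to sign.

Let $i(\gamma,\gamma')=1$, let $P$ be a $\gamma$-sphere and $Q$ a $\gamma'$-sphere, and put $k=[P]\cdot[Q]$. Since $t_\gamma t_{\gamma'}\gamma=\gamma'$, the sphere $Q'=\tau_P\tau_QP$ is a $\gamma'$-sphere. Hence
\[
(1-k^2)[P]\pm k[Q]=\pm[Q].
\]
If $k=0$, then $t_\gamma$ and $t_{\gamma'}$ act in the same way on homology. By conjugation the same holds for all pairs meeting once, and so for all Humphries generators. Then $\Mod_g$ surjects onto $\Z$, which is false. So $k\ne0$, the classes $[P]$ and $[Q]$ are independent, and $k=\pm1$. Any two classes in $\cN$ are joined by a sequence of classes in which neighbours meet once. So all the spheres in question are essential spherical objects of one category.

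Put $\ell=h(P,Q)$, an odd number. We have $T_QQ'\cong\tau_{Q'}Q'\approx Q'$, so $h(Q,Q')\le2$ by Lemma \ref{lem:twists}(3). On the other hand $h(Q,T_QP)=\ell$, and Lemma \ref{lem:twists}(1) gives
\[
h(P,T_QP)\ge \ell^2-2,\qquad h(Q,Q')=h(Q,T_PT_QP)\ge \ell(\ell^2-2)-\ell.
\]
Therefore $\ell=1$, which is axiom (b).

If $P'$ is another $\gamma$-sphere, then $T_Q^{-1}P\approx T_PQ\cong T_{P'}Q\approx T_Q^{-1}P'$, so $P\approx P'$. For arbitrary $\gamma,\gamma'$, the sphere $\tau_{V_\gamma}V_{\gamma'}$ is a $t_\gamma\gamma'$-sphere, and axiom (a) follows.
\end{proof}

\section{Homological algebra: matrix factorizations}\label{sec:mf}

Fix $g\ge2$ and put $m=2g+1$. Grade $S=\Lambda[[a,b]]$ by $\Z/m\times\Z/2$, with
\[
\deg a=(1,0),\qquad \deg b=(-1,1).
\]
We call the two components \textbf{weight} and \textbf{parity}. Although $b$ is odd, $S$ is commutative in the ordinary sense, and $S$-linearity involves no signs. Let $R\subset S$ be the subring of degree $(0,0)$. Its maximal ideal $\fn$ is minimally generated by
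\begin{equation}\label{eq:generators}
u=a^m,\qquad s=a^2b^2,\qquad p=ab^{m+1},\qquad z=b^{2m},
\end{equation}
and $p^2=sz$. We call $W\in\fn$ \textbf{admissible} if $W\equiv a^m \pmod b$.

\begin{definition}
Let $W\in\fn$. A \textbf{curved module} is a finitely generated graded $S$-module with an endomorphism $\delta$ of degree $(0,1)$ such that $\delta^2=W$. It is a \textbf{factorization} if the module is free. We write $\hom(X,X')$ for the $\Z/2$-graded complex of $S$-linear maps of weight zero, with differential $\partial\phi=\delta\phi-(-1)^{|\phi|}\phi\delta$.
\end{definition}

The homotopy category of factorizations is triangulated. It is split-closed: the closed even endomorphisms of a factorization form a finite algebra over the complete local ring $R$, so homotopy idempotents lift to idempotents. Cancelling unit entries of $\delta$ makes any factorization \textbf{minimal}, meaning that the ideal $I(X)\subset S$ generated by the entries of $\delta$ is proper.

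\begin{lemma}\label{lem:ideal}
If $X$ is minimal and $\Hom^0(X,X)=\Lambda$, then $\fn\subset I(X)$.
\end{lemma}
\begin{proof}
Multiplication by $f\in\fn$ is a closed even endomorphism, so $f-\lambda$ is null-homotopic for some $\lambda\in\Lambda$. Null-homotopic maps have entries in $I(X)$. Hence $\lambda=0$ and $f\in I(X)$.
\end{proof}

A factorization $X$ \textbf{represents} a curved module $N$ if there is a closed even map $X\to N$ inducing a quasi-isomorphism on $\hom(X',-)$ for every factorization $X'$. The functors $\hom(X',-)$ are exact. By the Yoneda lemma, a short exact sequence of represented modules gives an exact triangle of factorizations.

We use one way of simplifying a curved module $X$. Suppose $X=X_0\oplus X_1$ as a graded module, and the component $X_1\to X_0$ of $\delta$ is injective. Then $X_1\oplus\delta X_1$ is a contractible curved submodule, and dividing by it does not change the cohomology of $\hom(X',X)$.

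Suppose $W=f_1g_1+f_2g_2$ homogeneously, with $f_1,f_2$ a regular sequence. The \textbf{Koszul factorization} $K(f_1,f_2)$ is the exterior algebra over $S$ on generators $\theta_j$ of degree $\deg f_j+(0,1)$, with
\[
\delta=f_1\partial_1+f_2\partial_2+g_1\theta_1+g_2\theta_2,\qquad\partial_j=\partial/\partial\theta_j.
\]
It has rank four. Simplifying twice shows that it represents $S/(f_1,f_2)$, with $\delta=0$.

For $j\in\Z/m$ let $\Lambda_j$ be the residue field placed in degree $(j,0)$, and let $K_j$ be the copy of $K(a,b)$ representing it. For minimal $X$,
\begin{equation}\label{eq:count}
h(X,K_j)=\text{the number of basis elements of $X$ of weight $j$}.
\end{equation}
The basis of $K_j$ has weights $j,j+1,j-1,j$. So $h(K_j,K_k)$ is $2$ for $k=j$, is $1$ for $k=j\pm1$, and is $0$ otherwise. Put
\[
\cM(W)=\langle K_1,\dots,K_{2g}\rangle,\qquad T_j=T_{K_j}.
\]
Let $K_+$ be the copy of $K(a,b^{m-1})$ whose generator $1$ has weight $-1$.

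\begin{lemma}\label{lem:ends}
If $W$ is admissible, then $K_0\approx T_{2g}^{-1}\cdots T_2^{-1}K_1$ and $K_+\approx T_{2g}\cdots T_2K_1$. Each of these is an iterated extension of shifts of $K_1,\dots,K_{2g}$, taken once each.
\end{lemma}
\begin{proof}
For $1\le j\le 2g$ let $X_j$ be the Koszul factorization representing the ideal $(a)\subset\Lambda[a]/(a^{j+1})$. This module has composition factors $\Lambda_1,\dots,\Lambda_j$ and socle $\Lambda_j$. So $X_1=K_1$, and for $j\geq2$ the object $X_j$ is a shifted cone of a map $X_{j-1}\to K_j[1]$. The composition factors give $h(X_{j-1},K_j)=1$. The map is nonzero, because $X_j$ has rank four while a minimal model of $X_{j-1}\oplus K_j$ has larger rank. Thus $X_j\approx T_j^{-1}X_{j-1}$.

Since $W$ is admissible, $K(a^m,b)$ may be formed with $g_1=1$, and so it is contractible. The sequence $0\to(a)\to\Lambda[a]/(a^m)\to\Lambda_0\to0$ now gives $K_0\approx X_{2g}$.

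For $K_+$, let $X_j'$ represent the ideal $(b^{m-j})\subset\Lambda[b]/(b^m)$. Up to parity it has composition factors $\Lambda_1,\dots,\Lambda_j$, now with $\Lambda_j$ on top. The same argument gives $X_j'\approx T_jX'_{j-1}$, and $X'_{2g}\approx K_+$.
\end{proof}

A graded automorphism of $S$ taking $W$ to $W'$ gives an equivalence $\cM(W)\simeq\cM(W')$. For $\lambda\in\Lambda^*$, the rule $(X,\delta)\mapsto(X,\sqrt\lambda\,\delta)$ gives an equivalence $\cM(W)\simeq\cM(\lambda W)$. Both take $K_j$ to $K_j$, since they preserve $\Lambda_j$.

\section{Computation (I): the $A_\infty$-structures on a chain}\label{sec:compI}

\begin{proposition}\label{prop:versal}
For every chain $V_1,\dots,V_{2g}$ there are an admissible $W$ and an equivalence $\langle V_1,\dots,V_{2g}\rangle\simeq\cM(W)$ which takes each $V_j$ to $K_j$, up to shift.
\end{proposition}

We call such a $W$ a \textbf{potential} of the chain.

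\subsection{The zigzag algebra}
Shift the objects so that the generator $\alpha$ of each $\Hom^*(V_j,V_{j+1})$ is odd. By duality the generator $\beta$ of $\Hom^*(V_{j+1},V_j)$ is even, and we may scale the generators so that $\alpha\beta$ and $\beta\alpha$ equal $\eta$ wherever they are defined. All other products of $\alpha,\beta,\eta$ vanish, by parity or by the chain conditions. Call this algebra $Z$. The full subcategory on the $V_j$ is quasi-isomorphic to a minimal, strictly unital $A_\infty$-structure $\mu$ on $Z$.

Give $\beta$ and $\eta$ \textbf{order} $-1$, and give $\alpha$ and the units order $0$. Consider a normalized Hochschild cochain of arity $k$ and order $w$. Counting $\eta$ as $\alpha\beta$, its inputs contain $w$ more letters $\beta$ than its output. Inputs and output are paths with the same endpoints, so the inputs also contain $w$ more letters $\alpha$. Hence
\begin{equation}\label{eq:arity}
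w\le k\le 2w+2.
\end{equation}
In particular $\mu$ differs from the product of $Z$ only in positive order.

Write an admissible $W$ as $a^m+bU$. The differential of $K_j$ is then
\[
\delta=\delta_0+U\theta_2,\qquad \delta_0=a\partial_1+a^{m-1}\theta_1+b\partial_2.
\]
Let $\cB_W$ be the dg category with objects $K_1,\dots,K_{2g}$. Give $b,\theta_2$ order $1$ and $a,\theta_1$ order $0$. Then $\cB_{a^m}$ is the completion of an order-graded dg category $\cB$, defined over $\Lambda[[a]][b]$.

If we allow maps of all weights, the endomorphism algebra of an object of $\cB$ is a graded tensor product $\cE'\otimes\cE''$. Here $\cE'$ consists of endomorphisms of the factorization $a\cdot a^{m-1}$ over $\Lambda[[a]]$, and $\cE''$ of endomorphisms of the complex $b:\Lambda[b]\to\Lambda[b]$. Their cohomology algebras are $\Lambda[\alpha]/\alpha^2$ with $\alpha$ odd, and $D=\Lambda[\beta]/\beta^2$ with $\beta=\partial_2$ even. Thus $H(\cB)=Z$.

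Fix an order-preserving contraction of $\cB$ onto $Z$, compatible with units. Applying the homological perturbation lemma gives a strictly unital structure $\mu_W$ on $Z$, quasi-isomorphic to $\cB_W$. A monomial $a^ib^w$ of $W$ perturbs the differential in order $w$. So the order $w$ part of $\mu_W$ depends polynomially on the terms of $W$ of $b$-degree at most $w$. By \eqref{eq:arity}, the order zero part is the product of $Z$. In particular $\cB$ is formal.

\subsection{Hochschild cohomology}
Multiplication by $f\in R$ is a Hochschild cocycle of arity zero. Denote its class by $[f]$.

\begin{lemma}\label{lem:HH}
For $w\ge1$, the order $w$ part of $HH^{\mathrm{even}}(\cB)\cong HH^{\mathrm{even}}(Z)$ is spanned by the classes of the monomials $a^ib^w\in R$.
\end{lemma}
\begin{proof}
For $W=a^m$, the cones which build $K_0$ in Lemma \ref{lem:ends} preserve order. By Morita invariance we may add $K_0$ to $\cB$. The resulting category is the crossed product of $\cE'\otimes\cE''$ with the group of $m$th roots of unity, acting through the weight. Its Hochschild cohomology is the weight zero part of
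\[
\bigoplus_{\zeta^m=1}HH^*(\cE',\cE'_\zeta)\otimes HH^*(\cE'',\cE''_\zeta),
\]
where the subscript denotes the diagonal bimodule twisted by $\zeta$. The K\"unneth formula is valid in each order because the resolution used next has finite rank terms, and only finitely many of them contribute.

The inclusion $D\subset\cE''$ is a quasi-isomorphism. The periodic bimodule resolution of $D$ computes $HH^*(D,D_\zeta)$ as the cohomology of
\[
D\xrightarrow{(1-\zeta)\beta}D\xrightarrow{(1+\zeta)\beta}D\xrightarrow{(1-\zeta)\beta}\cdots .
\]
The term numbered $k\geq0$ has parity $k$, and its basis elements $1,\beta$ have orders $k,k-1$. Since $m$ is odd, $\zeta\neq-1$. For $\zeta\ne1$ the cohomology therefore lies in order $-1$. As $\cE'$ lies in order zero, these summands do not contribute.

For $\zeta=1$, the even cohomology of positive order has dimension one in each even order $w$, and vanishes in odd orders. It is spanned by $[b^w]$. Indeed, this class is nonzero, since it acts nontrivially on the cohomology of the complex $b^{w+1}:\Lambda[b]\to\Lambda[b]$, which is an iterated cone of copies of $b:\Lambda[b]\to\Lambda[b]$.

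Finally, the Hochschild cohomology of matrix factorizations of an isolated singularity is the Jacobian ring, acting by multiplication, and the stabilized residue field is a generator \cite{Dy}. So $HH^*(\cE')=\Lambda[a]/(a^{m-1})$, in even degree. Taking the weight zero part proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:versal}]
We first compute the effect of adding to $W$ a multiple $f$ of a monomial $a^ib^w\in R$, with $w\ge1$. The differential of $\cB_W$ changes by the commutator with $\xi=(f/b)\theta_2$, and $\delta_0\xi+\xi\delta_0=f$. Regard $\xi$ as a Hochschild cochain of $\cB$ of arity zero. Up to signs its coboundary is $f+[\xi,\cdot\,]$. So the first-order deformation $[\xi,\cdot\,]$ of $\cB$ has class $\pm[f]$. Quasi-isomorphic first-order deformations have the same class. Hence $\mu_{W+f}-\mu_W$ vanishes in orders below $w$, and its order $w$ part represents $\pm[f]$.

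Start with $W=a^m$, and suppose that $\mu$ and $\mu_W$ agree in orders below $w$, where $w\geq1$. By the $A_\infty$-equations, the order $w$ part of $\mu-\mu_W$ is an even Hochschild cocycle of $Z$. By Lemma \ref{lem:HH}, we can make it a coboundary by adding terms of $b$-degree $w$ to $W$. A gauge transformation of $\mu$ of order $w$ then removes it. The corrections to $W$ converge $b$-adically. The gauge transformations converge because, by \eqref{eq:arity}, each arity involves finitely many orders.

In the limit $\mu$ is isomorphic to $\mu_W$, and so is quasi-isomorphic to $\cB_W$. Passing to split-closed derived categories proves the proposition.
\end{proof}

\section{Computation (II): the potential of a curve system}\label{sec:compII}

In the notation \eqref{eq:generators}, an admissible $W$ can be written as
\[
W\equiv u+\kappa_ss+\kappa_pp+\kappa_zz\pmod{\fn^2}.
\]
We call $W$ \textbf{nondegenerate} if $\kappa_s(\kappa_p^2-4\kappa_s\kappa_z)\ne0$.

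\subsection{Finite determinacy}

\begin{lemma}\label{lem:normal}
A nondegenerate $W$ is carried by a graded automorphism of $S$ to a nonzero multiple of $W_*=u+s+p$. Hence all nondegenerate $W$ give equivalent categories $\cM(W)$, by equivalences preserving each $K_j$.
\end{lemma}
\begin{proof}
The substitution $a\mapsto a+\nu b^{m-1}$ takes $s$ to $s+2\nu p+\nu^2z$ and $p$ to $p+\nu z$. It fixes $u$ modulo $\fn^2$, since $m\ge5$. So we may assume that $\kappa_z=0$, and then $\kappa_s\kappa_p\neq0$. The exponent vectors of $u,s,p$ are not collinear. After scaling $a$, $b$ and $W$, we therefore have $W\equiv W_*\pmod{\fn^2}$.

Apply the three degree zero derivations $a\partial_a$, $\frac12b\partial_b$ and $b^{m-1}\partial_a$ to $W_*$. The results are
\[
mu+2s+p,\qquad s+(g+1)p,\qquad ms^g+2p+z.
\]
Let $\fj\subset R$ be the ideal they generate. Modulo $\fj+\fn^2$, we have $s\equiv-(g+1)p$ and $z\equiv-2p$, and $\fn$ is generated by $p$. So $\fn^2$ is generated by $p^2$ modulo $\fn\fj+\fn^3$. Modulo the same ideal, $p^2=sz\equiv2(g+1)p^2$, and therefore $p^2\equiv0$. By Nakayama's lemma, $\fn^2=\fn\fj$.

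Suppose $W-W_*\in\fn^k$ with $k\ge2$. Then $W-W_*=\xi W_*$, where $\xi$ is a combination of the three derivations with coefficients in $\fn^{k-1}$. These derivations preserve $\fn$, so $\exp(-\xi)W-W_*\in\fn^{2k-1}\subset\fn^{k+1}$. The successive automorphisms converge.
\end{proof}

\subsection{The coefficients $\kappa_p$ and $\kappa_z$}
Let $W$ be admissible. Call $E\in\cM(W)$ a \textbf{closing object} if it is spherical and
\[
h(E,K_{2g})=1,\qquad h(E,K_j)=0\ \text{ for }1\le j<2g,\qquad T_E^2K_+\approx K_0.
\]

\begin{lemma}\label{lem:closing}
A closing object $E$ has a model with basis $e_0,e_1$, of weights $-1,0$, and
\[
\delta e_0=xe_0+ye_1,\qquad \delta e_1=fe_0-xe_1,\qquad W=x^2+fy,
\]
where $\deg f=\deg a$ and $f\equiv a\pmod b$. In $S/(f)=\Lambda[[b]]$, the element $x$ is divisible by $b^{3m}$, and $y$ is a unit times $b^{m+1}$. In the coordinates $(f,b)$, the potential is admissible with $\kappa_z=0$ and $\kappa_p\ne0$.
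\end{lemma}
\begin{proof}
\emph{Step 1: the matrix.} Lemma \ref{lem:ends} gives $h(E,K_0)=h(E,K_+)=1$. By \eqref{eq:count}, a minimal model of $E$ has a basis $e_0,e_1$ of weights $-1,0$. Write $\delta e_0=xe_0+ye_1$ and $\delta e_1=fe_0+x'e_1$. The entries $x,x'$ are odd, so they are divisible by $b$. The equation $\delta^2=W$ gives $x^2+fy=W$ and $y(x+x')=0$. Hence $fy\equiv a^m\pmod b$ and $x'=-x$. Since $f$ has weight one, it is congruent to a unit times $a$, and in particular it is even. Rescale $e_1$ so that $f\equiv a\pmod b$.

Take $f$ as the new coordinate $a$; this keeps $W$ admissible. By degrees, modulo $a$ we have
\[
x=x_1b^m+O(b^{3m}),\qquad y=y_1b^{m+1}+O(b^{3m+1}),\qquad x_1,y_1\in\Lambda.
\]
Lemma \ref{lem:ideal} gives $b^{2m}\in(a,x,y)$, so $(x_1,y_1)\neq(0,0)$. It remains to show that $x_1=0$, for then $W=x^2+ay$ has $\kappa_z=0$ and $\kappa_p=y_1\neq0$.

\emph{Step 2: an involution.} Put $\overline{(X,\delta)}=(X,-\delta)$ and $\bar\phi=(-1)^{|\phi|}\phi$. This is a dg involution of curved modules. We claim that $\Hom^*(\bar E,E)\ne0$.

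Let $X$ be the cone of the natural map $K_+\to T_E^2K_+\approx K_0$. It lies in $\langle E\rangle$. It is nonzero, since the map kills $\Hom^*(E,K_+)\ne0$. Up to shift, $X$ represents the cone $N=K_+\oplus\Lambda_0$ of a homogeneous map $K_+\to\Lambda_0$. This map vanishes on the basis elements $1$ and $\theta_1\theta_2$, whose weights are $-1$ and $1$. Consider the $S$-linear operator on $N$ which is $-1$ on $\theta_1,\theta_2$ and $+1$ on $1$, $\theta_1\theta_2$ and $\Lambda_0$. It anticommutes with the differential. So $\bar N\cong N$, and hence $\bar X\cong X$. Thus $\langle\bar E\rangle$ and $\langle E\rangle$ share a nonzero object, which proves the claim.

\emph{Step 3: the coefficient $x_1$.} Dividing $E$ by $Se_1\oplus S\delta e_1$ shows that it represents $N_E=\Lambda[[b]]e_0$, with $\delta=x$. Write a map $\phi:\bar E\to N_E$ as $\phi(e_j)=\phi_je_0$. This identifies $\hom(\bar E,N_E)$ with
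\begin{equation}\label{eq:homspace}
\Lambda[[b^m]]\oplus b^{m-1}\Lambda[[b^m]].
\end{equation}
With $\epsilon=(-1)^{|\phi|}$, the differential is
\[
\partial(\phi_0,\phi_1)=\bigl((1+\epsilon)x\phi_0+\epsilon y\phi_1,\ (1-\epsilon)x\phi_1\bigr).
\]
The map $(b^{mk},0)$ has parity $k$, and $(0,b^{m-1+mk})$ has parity $k+1$. Consider the subcomplex $\{\phi_1=0\}$ and its quotient. In both, the differential multiplies the $k$th monomial by $2x$ for even $k$ and kills it for odd $k$. If $x_1\ne0$, then $x$ is $b^m$ times a unit of $\Lambda[[b^{2m}]]$, and both complexes are acyclic. This contradicts Step 2.
\end{proof}

Let $(V_\gamma)$ be a curve system, and identify $\cA$ with $\cM(W)$ by Proposition \ref{prop:versal}. The hyperelliptic involution $\iota=t_1\cdots t_{2g}t_{2g+1}^2t_{2g}\cdots t_1$ fixes $c_1$. It follows that
\begin{equation}\label{eq:hyperelliptic}
t_{2g+1}^2(t_{2g}\cdots t_2c_1)=t_{2g}^{-1}\cdots t_2^{-1}c_1.
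\end{equation}
By Lemmas \ref{lem:system} and \ref{lem:ends}, $V_{c_{2g+1}}$ is therefore a closing object.

\subsection{The coefficient $\kappa_s$}

\begin{proposition}\label{prop:nondeg}
For a curve system of genus $g\ge3$, the chain $V_{c_1},\dots,V_{c_{2g}}$ has a nondegenerate potential.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:closing} we may assume that $\kappa_z=0$ and $\kappa_p\neq0$. We show that $\kappa_s\ne0$, using the Humphries object $V_d$.

Among $K_1,\dots,K_{2g}$, only $K_4$ is not orthogonal to $V_d$, and $h(V_d,K_4)=1$. Lemma \ref{lem:ends} gives $h(V_d,K_0)=1$. By \eqref{eq:count}, a minimal model of $V_d$ has rank two, with weights $0$ and $4$. Its diagonal entries have degree $(0,1)$, and its off-diagonal entries $f,y$ have weights $\pm4$.

By Lemma \ref{lem:ideal}, $a^2b^2\in I(V_d)$. So some entry contains a monomial dividing $a^2b^2$. Such monomials have weight $0$, $\pm1$ or $\pm2$. Since $m\ge7$, none of them occurs in $f$ or $y$. The only one of degree $(0,1)$ is $ab$, so some diagonal entry $x$ contains $ab$ with a coefficient $x_0\ne0$. The equation $W=x^2+fy$ gives $\kappa_s=x_0^2\ne0$.
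\end{proof}

\section{Computation (III): comparison with the surface}\label{sec:compIII}

\begin{proof}[Proof of Proposition \ref{prop:B}]
The first assertion is Lemma \ref{lem:system}(2). Apply Proposition \ref{prop:nondeg} to the given curve system and to the system of Example \ref{ex:geodesics}. By Lemma \ref{lem:normal} and (S3), there is an equivalence $\Psi:\cA\to D^\pi\cF(\Sigma_g)$ with $\Psi V_{c_j}\approx L_{c_j}$ for $j\le2g$. By (S4), each $\Psi V_\gamma$ is a brane on some class $\psi(\gamma)$. By (S2),
\begin{equation}\label{eq:equivariant}
\psi(t_\gamma^{\pm1}\gamma')=t_{\psi(\gamma)}^{\pm1}\psi(\gamma').
\end{equation}

The class $\psi(d)$ is not one of $c_1,\dots,c_{2g}$, because none of these has $c_4$ as its only neighbour. By (S1) it meets $c_4$ once and misses the others. The complement of $c_1\cup\dots\cup c_{2g}$ is a disc, so such a curve is determined by which of the two arcs of $c_4\setminus(c_3\cup c_5)$ it crosses. The two possibilities are $d$ and $\iota d$. Since $\iota$ fixes every $c_j$, we may compose $\Psi$ with an area-preserving representative of $\iota$ and assume that $\psi(d)=d$.

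Now $\psi$ fixes all Humphries curves. By \eqref{eq:equivariant} it commutes with $\Mod_g$, and so it is the identity.
\end{proof}

Proposition \ref{prop:C} also needs the surface of genus two, where the proof of Proposition \ref{prop:nondeg} does not apply. We use a second closing object instead.

\begin{lemma}\label{lem:surface}
For every $g\ge2$, the chain $L_{c_1},\dots,L_{c_{2g}}$ has a nondegenerate potential $W_\Sigma$.
\end{lemma}
\begin{proof}
Let $E=L_{c_{2g+1}}$, and let $E'$ be the same curve with holonomy $-1$. Then $\Hom^*(E',E)=0$. Choose a flat $\{\pm1\}$-bundle on $\Sigma_g$ which is nontrivial on $c_{2g+1}$ and trivial on $t_{2g}\cdots t_2c_1$. It is also trivial on the curve \eqref{eq:hyperelliptic}. Tensoring with it takes $E$ to $E'$ and fixes $K_+$ and $K_0$. Together with (S1), this shows that $E'$ is a closing object.

Let $x,y,f$ and $x',y',f'$ be the entries given by Lemma \ref{lem:closing} for $E$ and $E'$. Take coordinates with $a=f$, so that $\kappa_z=0$ and $\kappa_p\ne0$. Suppose that $\kappa_s=0$.

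The curve $f'=0$ has the form $a=\nu b^{m-1}+O(b^{3m-1})$. On it $W=\kappa_p\nu b^{2m}+O(b^{4m})$, and also $W=x'^2=O(b^{6m})$. Hence $\nu=0$. Modulo $a$ we now have
\[
f'\in(b^{3m-1}),\qquad x,x'\in(b^{3m}),\qquad y'\in(b^{m+1}).
\]
The complex $\hom(E',N_E)$ has underlying space \eqref{eq:homspace}, which is free of rank four over $\Lambda[[z]]$. These divisibilities say that its differential is divisible by $z$. So it is not acyclic, contradicting $\Hom^*(E',E)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:C}]
Let $W$ be a potential of the chain, and put $W_\lambda=(1-\lambda)W+\lambda W_\Sigma$. This is admissible for all $\lambda\in\Lambda$. By Lemma \ref{lem:surface}, it is nondegenerate for all but finitely many $\lambda$.

By \eqref{eq:arity}, each operation of $\mu_{W_\lambda}$ is polynomial in $\lambda$. So we have an $A_\infty$-structure on $Z\otimes\Lambda[\lambda]$. Form $T_\sw K_j$ as a twisted complex over $\Lambda[\lambda]$, using chain-level morphism complexes in each twist. Then $\hom(T_\sw K_j,K_k)$ is a finite free complex over $\Lambda[\lambda]$, whose fibre at $\lambda$ computes the corresponding morphism space in $\cM(W_\lambda)$.

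At $\lambda=0$ its cohomology has dimension $h(T_\sw V_j,V_k)$. For general $\lambda$, Lemma \ref{lem:normal} shows that the dimension is $h(L_{t_\sw c_j},L_{c_k})$, which is at least $i(t_\sw c_j,c_k)$. The result follows from upper semicontinuity.
\end{proof}

\section{Computation (IV): the smooth monodromy}\label{sec:compIV}

In this section $g=4$ and $H=H_1(\Sigma_4;\Z)$, with symplectic basis $a_j,b_j$ and $\vartheta=\sum a_j\wedge b_j$. For the analogous problem for hypersurfaces in $\PP^4$, see Randal-Williams \cite{RW}.

\subsection{The Chillingworth subgroup}
A \emph{genus one bounding pair map} is $B=t_\gamma t_{\gamma'}^{-1}$, where $\gamma,\gamma'\in\cN$ are disjoint and cobound a surface of genus one. We use three theorems of Johnson.
\begin{itemize}
\item These maps generate $\cI$ \cite{J1}.
\item There is an equivariant surjection $J:\cI\to\bigwedge^3H/(\vartheta\wedge H)$ with $J(B)=\pm a_1\wedge b_1\wedge[\gamma]$, when $a_1,b_1$ lie in the genus one side \cite{J2}.
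\item The kernel of $J$ is generated by separating twists \cite{J3}.
\end{itemize}
Let $\mathsf C:\bigwedge^3H\to H$ be the contraction $x\wedge y\wedge z\mapsto(x\cdot y)z+(y\cdot z)x+(z\cdot x)y$. Since $\mathsf C(\vartheta\wedge x)=3x$, we get a surjection $\mathsf CJ:\cI\to H/3H$.

The group $H_1(U\Sigma_4)$ is an extension of $H$ by the fibre class $\zeta$, which has order $6$. The twist $t_\gamma$ acts on it by the transvection in the tangent lift of $\gamma$. For a genus one bounding pair the two lifts differ by $\pm2\zeta$. Hence $f\in\cI$ acts by $\tilde x\mapsto\tilde x\pm2\,(x\cdot \mathsf CJ(f))\,\zeta$, as in \cite{J2}. Thus
\[
\Ch=\ker(\mathsf CJ),\qquad \cI/\Ch\cong(\Z/3)^8,
\]
and $\Ch$ contains all separating twists.

\begin{lemma}\label{lem:necessary}
We have $\ker\bar\rho\subset\Ch$.
\end{lemma}
\begin{proof}
Let $P\to Y$ be the pullback of the Hopf bundle $S^7\to\PP^3$. A diffeomorphism of $Y$ preserving the hyperplane class lifts to a bundle automorphism of $P$. The lift is unique up to isotopy, since $H^1(Y)=0$. So $\Mod_4$ acts on $H_3(P)$ through $\bar\rho$.

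The manifold $P$ is the blow-up of $S^7$ along the preimage of $C$. As $C$ is canonical, this preimage is the circle bundle of $\mathcal O(-1)|_C\cong TC$, namely $U\Sigma_4$. The blow-up formula gives $H_3(P)\cong H_1(U\Sigma_4)$. This isomorphism is equivariant, because the isomorphism of line bundles is unique up to a scalar, and scalars act trivially on homology.
\end{proof}

\subsection{Smooth relations}
Let $\Theta_7=\pi_0\Diff_\partial(D^6)\cong\Z/28$. Its image in the oriented mapping class group of a connected six-manifold is central, and does not depend on the choice of disc. Compare the next lemma with \cite{KRW}.

\begin{lemma}\label{lem:theta}
Let $\dim M=6$, and let $V_1,\dots,V_{2k}$ be Lagrangian spheres with the algebraic intersection numbers of an $A_{2k}$-chain. Then the smooth isotopy class of $(\tau_{V_1}\cdots\tau_{V_{2k}})^{4k+2}$ lies in the image of $\Theta_7$.
\end{lemma}
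\begin{proof}
By the Whitney trick, move the spheres smoothly so that their geometric intersections are those of a chain. Carry the twists along, and shrink their supports into a regular neighbourhood $N$ of the union. This is a $2$-connected plumbing with unimodular intersection form. So $\partial N=S^5$, and $N$ is $\#_k(S^3\times S^3)$ minus a disc \cite{Wall}.

By Kreck's theorem \cite{Kre}, \cite[\S1]{Kra}, the group $\pi_0\Diff_\partial(N)/\Theta_7$ is an extension of $\mathrm{Sp}_{2k}(\Z)$ by $H^3(N;\Z)$, with the standard action. The element $\phi=(\tau_{V_1}\cdots\tau_{V_{2k}})^{2k+1}$ acts on $H_3(N)$ by $-1$, by the same Picard--Lefschetz calculation as for a chain of curves. So $\phi^2$ defines an element of $H^3(N;\Z)$. It commutes with $\phi$, so it equals its own negative and is zero.
\end{proof}

\begin{lemma}\label{lem:central}
The group $\bar\rho(\Ch)$ lies in the image of $\Theta_7$.
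\end{lemma}
\begin{proof}
If $[\gamma]\cdot[\gamma']=0$, then $t_\gamma$ and $t_{\gamma'}$ commute on $H\cong H_3(Y)$, so $[V_\gamma]\cdot[V_{\gamma'}]=0$. If $i(\gamma,\gamma')=1$, the homological calculation in the proof of Proposition \ref{prop:A} gives $[V_\gamma]\cdot[V_{\gamma'}]=\pm1$. By the chain relation and Lemma \ref{lem:theta}, $\bar\rho$ takes separating twists, and hence $\ker J$, into the image of $\Theta_7$. It is therefore enough to show that $J(\ker\bar\rho)\supset J(\Ch)$.

When $[\gamma]\cdot[\gamma']=0$, the Whitney trick makes $V_\gamma$ and $V_{\gamma'}$ disjoint, so $\bar\rho(t_\gamma)$ and $\bar\rho(t_{\gamma'})$ commute. Take a bounding pair map $B$ whose curves have class $a_3$, with $J(B)=a_1\wedge b_1\wedge a_3$, and a curve $\gamma$ of class $a_1+a_2$. Then the commutator $[t_\gamma,B]$ lies in $\ker\bar\rho$, and
\[
J([t_\gamma,B])=(t_\gamma-1)J(B)=\pm a_1\wedge a_2\wedge a_3.
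\]

Since $\ker\bar\rho$ is normal, its image under $J$ contains the $\mathrm{Sp}_8(\Z)$-orbit of this element. Up to sign, the orbit contains all monomials in the basis with three distinct indices. It also contains $(a_j+a_k)\wedge(b_j-b_k)\wedge x_l$, for distinct $j,k,l$ and $x_l\in\{a_l,b_l\}$. So its span contains $(a_j\wedge b_j-a_k\wedge b_k)\wedge x_l$. These elements and the monomials span $\ker\mathsf C$. Finally $\ker\mathsf C$ surjects onto $J(\Ch)$, because $\mathsf C\xi=3x$ implies $\mathsf C(\xi-\vartheta\wedge x)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:D}]
By Lemma \ref{lem:necessary}, it remains to show that $A=\bar\rho(\Ch)$ is trivial. By Lemma \ref{lem:central} it is central of order dividing $28$, while $\bar\rho(\cI)/A$ is a $3$-group. Hence $\bar\rho(\cI)$ is the direct product of $A$ and its unique Sylow $3$-subgroup. Projection gives a surjection $\pi:\cI\to A$ which is invariant under conjugation by $\Mod_4$.

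All genus one bounding pair maps are conjugate, so they have a common image $v$, and $v$ generates $A$. The inverse of such a map is another one, so $v^2=1$. The surface $\Sigma_4$ is cut into three twice-holed tori by three homologous curves $\gamma_1,\gamma_2,\gamma_3$. The relation
\[
(t_{\gamma_1}t_{\gamma_2}^{-1})(t_{\gamma_2}t_{\gamma_3}^{-1})(t_{\gamma_3}t_{\gamma_1}^{-1})=1
\]
gives $v^3=1$. Therefore $v=1$.
\end{proof}

\begin{thebibliography}{dSRS}

\bibitem[AS]{AS} D. Auroux and I. Smith, \emph{Fukaya categories of surfaces, spherical objects, and mapping class groups}, Forum Math. Sigma \textbf{9} (2021); arXiv:2006.09689.

\bibitem[DS]{DS} A. Daemi and C. Scaduto, \emph{The mapping class group action on the odd character variety is faithful}, arXiv:2503.13350.

\bibitem[dSRS]{dSRS} V. de Silva, J. Robbin and D. Salamon, \emph{Combinatorial Floer homology}, Mem. Amer. Math. Soc. \textbf{230} (2014).

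\bibitem[Dy]{Dy} T. Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. \textbf{159} (2011).

\bibitem[Ef]{Ef} A. Efimov, \emph{Homological mirror symmetry for curves of higher genus}, Adv. Math. \textbf{230} (2012).

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[J79]{J1} D. Johnson, \emph{Homeomorphisms of a surface which act trivially on homology}, Proc. Amer. Math. Soc. \textbf{75} (1979).

\bibitem[J80]{J2} D. Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. \textbf{249} (1980).

\bibitem[J85]{J3} D. Johnson, \emph{The structure of the Torelli group II}, Topology \textbf{24} (1985).

\bibitem[Ke]{Ke} A. Keating, \emph{Dehn twists and free subgroups of symplectic mapping class groups}, J. Topol. \textbf{7} (2014).

\bibitem[KRW]{KRW} A. Keating and O. Randal-Williams, \emph{On the order of Dehn twists}, New York J. Math. \textbf{29} (2023).

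\bibitem[KS]{KS} M. Khovanov and P. Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[Kim]{Kim} Y. Kim, \emph{Calabi--Yau dimensions of monotone Fukaya summands from infinitesimal gradings}, arXiv:2611.23163.

\bibitem[Kra]{Kra} M. Krannich, \emph{Mapping class groups of highly connected $(4k+2)$-manifolds}, Selecta Math. \textbf{26} (2020).

\bibitem[Kre]{Kre} M. Kreck, \emph{Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, in Algebraic Topology, Aarhus 1978, Lecture Notes in Math. 763, Springer, 1979.

\bibitem[LU]{LU} Y. Lekili and K. Ueda, \emph{Homological mirror symmetry for Milnor fibers via moduli of $A_\infty$-structures}, J. Topol. \textbf{15} (2022).

\bibitem[RW]{RW} O. Randal-Williams, \emph{Monodromy and mapping class groups of 3-dimensional hypersurfaces}, arXiv:2308.06397.

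\bibitem[RB]{RB} N. Rubin-Blaier, \emph{The quantum Johnson homomorphism and symplectomorphism of 3-folds}, arXiv:1712.00339.

\bibitem[Sch]{Sch} P. Schmutz Schaller, \emph{Mapping class groups of hyperbolic surfaces and automorphism groups of graphs}, Compositio Math. \textbf{122} (2000).

\bibitem[Se03]{SeLES} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology \textbf{42} (2003).

\bibitem[Se08a]{Sebook} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[Se08b]{Se4d} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, in Symplectic 4-manifolds and algebraic surfaces, Lecture Notes in Math. 1938, Springer, 2008.

\bibitem[Se11]{Seg2} P. Seidel, \emph{Homological mirror symmetry for the genus two curve}, J. Algebraic Geom. \textbf{20} (2011).

\bibitem[ST]{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001).

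\bibitem[Sh]{Sh} N. Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{124} (2016).

\bibitem[Sm]{Sm} I. Smith, \emph{Floer cohomology and pencils of quadrics}, Invent. Math. \textbf{189} (2012).

\bibitem[Wa]{Wall} C. T. C. Wall, \emph{Classification problems in differential topology V: on certain 6-manifolds}, Invent. Math. \textbf{1} (1966).

\bibitem[WW]{WW} K. Wehrheim and C. Woodward, \emph{Exact triangle for fibered Dehn twists}, Res. Math. Sci. \textbf{3} (2016).

\bibitem[WZ]{WZ} D. Wu and N. Zhang, \emph{The derived Picard group of Fukaya categories of closed surfaces}, arXiv:2609.37403.

\end{thebibliography}

\end{document}
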